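\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\C}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cS}{\mathcal{S}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\fO}{\mathfrak{O}}\newcommand{\fP}{\mathfrak{P}}\newcommand{\fv}{\mathfrak{v}}\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fd}{\mathfrak{d}}\newcommand{\fm}{\mathfrak{m}}\newcommand{\fr}{\mathfrak{r}}\newcommand{\fl}{\mathfrak{l}}
\newcommand{\bF}{\mathbf{F}}\newcommand{\bi}{\mathbf{i}}\newcommand{\bj}{\mathbf{j}}\newcommand{\be}{\mathbf{e}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Nm}{\mathrm{N}}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}\newcommand{\disc}{\mathrm{disc}}\newcommand{\wh}{\widehat}
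\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\font\cyr=wncyr10 \newcommand{\Sha}{\hbox{\cyr X}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Non-vanishing of elliptic $L$-values over $S_n$-fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a semistable elliptic curve over $\Q$ with odd algebraic central $L$-value. Under hypotheses on the $2$-division field of $E$, we prove for every $n\geq 2$ that $L(E/K,1)\neq0$ for infinitely many totally real fields $K$ of degree $n$ with Galois group $S_n$. Consequently $E(K)=E(\Q)$ and $\Sha(E/K)$ is finite for infinitely many such fields.

The proof studies the base change of $E$ to $K$ modulo $2$ at the fixed points of the Fricke involution. One odd value there forces a Waldspurger period to be odd. As $K$ varies, these values are governed by a modular form in one variable.
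\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Mordell--Weil group of an elliptic curve $E/\Q$ may or may not grow in a number field $K$. The Birch and Swinnerton-Dyer conjecture ties the growth to the vanishing of $L(E/K,s)/L(E,s)$ at $s=1$. In a natural family of fields, the growth is expected to be usually as small as the root number allows. Growth can be exhibited by writing down points, whereas its absence calls for a descent or a non-vanishing theorem.

The case of quadratic fields is the classical subject of quadratic twists. Mazur and Rubin \cite{MR} found infinitely many cyclic extensions of suitable prime power degree in which $E$ acquires no new point. Later work treats other abelian fields \cite{FN}, quartic fields \cite{Ke}, radical extensions \cite{SW} and $\ell$-extensions \cite{PR}. All these fields have solvable Galois closure. A typical field of degree $n$ should instead be an \emph{$S_n$-field}, one whose Galois closure has group $S_n$. Lemke Oliver and Thorne \cite{LT} showed that the rank grows in many $S_n$-fields. We consider the opposite question.
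\begin{itemize}
\item[(Q)] Given $E$ and $n$, is $E(K)=E(\Q)$ for infinitely many $S_n$-fields $K$?
\end{itemize}
For $n\geq5$ these fields cannot be reached by successive twists by characters. We know of no curve without complex multiplication for which (Q) had been answered in such a degree.

Let $N$ be the conductor of $E$, $\Delta_E$ its minimal discriminant and $\Omega_E$ its least positive real N\'eron period. We make the following hypotheses.
\begin{itemize}
\item[(H1)] $N$ is square-free, $N\equiv1\bmod 4$ and $\Q(\sqrt{\Delta_E})=\Q(\sqrt{-N})$.
\item[(H2)] $E(\Q)[2]=0$.
\item[(H3)] $L(E,1)/\Omega_E$ is a $2$-adic unit.
\end{itemize}
For these curves we answer (Q) in every degree.

\begin{thm}\label{main}
Let $E/\Q$ satisfy {\rm(H1)--(H3)}. Let $n\geq2$ and let $\Sigma$ be a finite set of primes. There are infinitely many totally real $S_n$-fields $K$ such that
\begin{itemize}
\item[(i)] every prime in $\Sigma$ splits completely in $K$,
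\item[(ii)] $L(E/K,1)\neq0$, and
\item[(iii)] $E(K)=E(\Q)$ and $\Sha(E/K)$ is finite.
\end{itemize}
\end{thm}

\begin{remark}
(1). An example is $y^2+xy=x^3-x^2-8x-7$, for which $\Delta_E=-109$ and $L(E,1)=\Omega_E$ (\cite{Cr}).

(2). Under (H1) and (H2), the Birch and Swinnerton-Dyer conjecture makes (H3) equivalent to the vanishing of the $2$-Selmer group. So the heuristics of \cite{PoR} suggest that the theorem applies to a positive proportion of elliptic curves. We do not prove this. Nor do we answer (Q) for all curves; in particular, curves of positive rank are not covered.
\end{remark}

The proof also treats infinitely many quadratic twists of each such curve. Let $a_p$ denote the $p$-th coefficient of $L(E,s)$.

\begin{thm}\label{twist}
In the situation of Theorem \ref{main}, let $d\nmid 3N$ be a prime with $d\equiv3\bmod4$ and $a_d$ odd. The fields $K$ can be chosen so that $L(E/K(\sqrt{-d}),1)\neq0$. The conclusion of Theorem \ref{main} holds for the twist of $E$ by $\Q(\sqrt{-d})$ as well.
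\end{thm}

Let us outline the proof. Let $\bF_K$ be the Hilbert newform of $E/K$, normalised by its Fourier expansion. Its values modulo $2$ at the points with CM by $K(\sqrt{-N})$ define an invariant $c(K)\in\overline{\F}_2$. Hypothesis (H3) gives $c(\Q)\neq0$. Two further facts are needed.
\begin{itemize}
\item If $c(K)\neq0$, then $L(E/K,1)\neq0$.
\item If $c(K)\neq0$ for a field of degree $n-1$, then the same holds for many fields of degree $n$.
\end{itemize}

For the first, the Fricke involution pairs off the terms of a Hecke operator that leave its fixed locus. Restriction to the fixed locus is therefore Hecke-equivariant modulo $2$. If $c(K)\neq0$, this bounds the number of newforms congruent to $\bF_K$. On a definite quaternion algebra, the fixed points already account for that many forms. This determines the quaternionic eigenform modulo $2$ at the fixed points, and so the parity of a toric period.

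For the second, we sum base changes to $\Q[X]/(f)$ over monic real-rooted polynomials $f$ of degree $n$, graded by the sum of the squares of the roots. The resulting series is modular, by induction on $n$. We arrange that only fields contribute at one cusp, while $K\times\Q$ contributes at another. The $q$-expansion principle then produces the required field.

Several ingredients have precedents. Parity arguments with an involution go back to Heegner and Birch \cite{Bi}. Kazalicki and Kohen \cite{KK} studied the parity of quaternionic eigenforms at fixed points, and Treumann and Venkatesh \cite{TV} developed Smith theory for automorphic forms in general. Dihedral Hecke algebras at $2$ appear in Calegari--Emerton \cite{CE}. For quadratic twists, Zhai \cite{Zh} proved non-vanishing under hypotheses close to ours. Our orbital integrals are variants of those of Jacquet and Rallis \cite{JR}, and the induction follows the use of partial Fourier transforms by W.~Zhang \cite{WZ} and Beuzart-Plessis \cite{BP}. Replacing a global character by the Satake parameters of a cusp form is an idea of Ikeda \cite{Ik}. For $n=2$ the series is related to Zagier's work \cite{Za}. The use of modular forms modulo a prime to find non-vanishing twists is modelled on \cite{Br} and \cite{OS}.

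In \S2 we define $c(K)$, bound the congruent newforms and treat $K=\Q$. In \S3 we compute the toric period. In \S4 we construct the generating series and vary the field. In \S5 we combine these results.

\section*{Notation}
Fix a valuation ring $\fO$ of $\overline\Q\subset\C$ above $2$, with maximal ideal $\fP$ and residue field $\F$. Congruences between algebraic numbers are modulo $\fP$.

For a ring $C$, put $\wh C=C\otimes\wh\Z$ and $C_p=C\otimes\Z_p$. We write $\cS$ for Schwartz--Bruhat functions and $1_Y$ for the indicator function of $Y$. Let $\be$ be the character $x\mapsto e^{2\pi ix}$ of $\wh\Q/\wh\Z=\Q/\Z$. Additive measures are self-dual. Measures on general linear groups and on unit groups give volume one to the standard maximal compact subgroup.

We put $q^m=e^{2\pi im\tau}$ and write $\eta$ for the Dedekind function. Modular forms are holomorphic and on congruence subgroups.

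\section{CM values}
This section concerns Hilbert modular forms modulo $2$ at CM points. We fix notation in \S2.1, study the Hecke action in \S2.2 and use (H3) in \S2.3.

\subsection{Setup}
From now on $E$ satisfies (H1)--(H3). Put $k=\Q(\sqrt{-N})$. Then $\cO_k=\Z[\sqrt{-N}]$, the ramified primes of $k$ are the divisors of $2N$, and $\Q(E[2])$ is an $S_3$-extension of $\Q$ containing $k$.

The reduction at $2$ is ordinary, for otherwise inertia would act on $E[2]$ through a group of order $3$. So the decomposition group at each $p\mid2N$ stabilises a line in $E[2]$. Hence $\Q(E[2])/k$ is unramified. Let $\chi$ be one of the two corresponding cubic characters of the class group of $k$, with values in $\F^\times$. We make the choice in \S2.3.

Let $A$ be a product of totally real fields, of total degree $n$. A \emph{form over $A$} is a Hilbert cusp form $F(\tau,g)$ of parallel weight two and trivial central character, with $\tau=(\tau_i)$ and $g\in\GL_2(\wh A)$. Thus
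$$F(\gamma\tau,\gamma g)=\prod_i(c_i\tau_i+d_i)^2(\det\gamma_i)^{-1}\cdot F(\tau,g)\qquad(\gamma\in\GL_2(A)^+).$$
It is determined by the function $a_F$ on $\wh A^\times$ in its expansion
\begin{equation}\label{exp}
F\big(\tau,\smat yx01\big)=|y|\sum_{\nu\gg0}a_F(\nu y)\,\be(-\tr\,\nu x)\,e^{2\pi i\sum\nu_i\tau_i}.
\end{equation}
A point $\tau$ of the upper half plane is identified with $(\tau,\dots,\tau)$. Then $F(\tau,g)$ is an elliptic cusp form of weight $2n$.

By Dieulefait \cite{Di}, the newform of $E$ has a base change to every totally real field. Let $\bF_A$ be the product of the normalised base change newforms over the factors of $A$. Let $\pi_A=\otimes_p\pi_{A,p}$ be the representation of $\GL_2(\wh A)$ that it generates. Through $F\mapsto a_F$ we realise $\pi_{A,p}$ on functions on $A_p^\times$. This is the Kirillov model divided by $|y|$. Write $\bF_A=\otimes\xi_p^0$, where $\xi_p^0$ takes the value $1$ at a generator of the inverse different.

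\begin{defn}
The algebra $A$ is admissible if $A_p\cong\Q_p^n$ for all $p\mid2N$.
\end{defn}

Let $K$ be an admissible field of degree $n$. Its Galois closure is unramified at $2N$, hence linearly disjoint from $\Q(E[2])$. Put
$$M=Kk,\qquad \cC=\wh M^\times/M^\times\wh K^\times\wh\cO_M^\times,\qquad\chi_K=\chi\circ\Nm_{M/k}.$$
We have $\cO_M=\cO_K[\sqrt{-N}]$, and $\chi_K$ is a character of $\cC$ of order $3$.

Embed $k$ in $M_2(\Q)$ by sending $\sqrt{-N}$ to $w=\smat0{-1}N0$. The fixed point of $w$ is $\tau_0=i/\sqrt N$. For a form $F$ put
$$F^*(g)=F(\tau_0,g)/\eta(\tau_0)^{4n}.$$
Then
\begin{equation}\label{left}
F^*(mg)=\Nm_{M/k}(m/\overline m)\,F^*(g)\qquad(m\in M^\times).
\end{equation}
The factor is $\equiv1$, because $2$ ramifies in $k$. For $m=w$ it equals $(-1)^n$.

Consider the span of the newforms of level $N\cO_K$ that satisfy $F(\tau,gw)=(-1)^nF(\tau,g)$. Let $S$ be the subgroup of forms for which $a_F$ takes values in $\Z$. It is a full lattice (\cite{Sh}), stable under the Hecke operators $T_\fv$. For $\fv\mid N$, the operator $T_\fv$ is minus the translation by the local component $w_\fv$. The root number of $E$ is $+1$ by (H3), and the primes dividing $N$ split in $K$. Hence $\bF_K\in S$. Let $a_\fv$ be its eigenvalues.

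\subsection{Hecke operators}
We first establish the integrality of CM values, with some control at the $2$-isogenous points. Write $T_\fv F(g)=\sum_hF(gh)$ for $\fv\nmid N$. Here $h\in\GL_2(K_\fv)$ runs over the neighbours of the standard vertex in the tree.

\begin{lem}\label{integral}
Let $F\in S$, and let $g\in\GL_2(\wh K)$ have $2$-component in $\GL_2(\cO_{K,2})$. Then $F^*(g)\in\fO$. If $h$ is a neighbour at a prime $\fv\mid2$, then $2F^*(gh)\in\fP$.
\end{lem}

\begin{proof}
A modular function that is holomorphic on the upper half plane and has coefficients in $\fO$ at every cusp is integral over $\fO[j]$. Its value at $\tau_0$ therefore lies in $\fO$.

For $\gamma\in\SL_2(\Z)$ we have $F(\cdot,g)|\gamma=F(\cdot,\gamma^{-1}g)$. By the Iwasawa decomposition, $\gamma^{-1}g=\smat yx01\kappa$, where $\kappa$ lies in the group generated by the centre, the level subgroup and the $w_{\fv'}$ with $\fv'\mid N$. Such $\kappa$ preserve $S$. By \eqref{exp}, the coefficients of $F(\cdot,g)|\gamma$ lie in $|y|\fO$. As $|y|$ is a $2$-adic unit, the first claim follows.

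For the second, choose $\gamma_0\in\SL_2(\Z)$ such that $g_\fv h$ and $\gamma_0\smat1002$ give the same vertex. The same argument shows that $F(\cdot,gh)|\gamma$ has coefficients in $2\fO$ if $\gamma\in\gamma_0\Gamma_0(2)$, and in $\frac12\fO$ otherwise. Let
$$u(\tau)=2^{12}\big(\eta(2\gamma_0^{-1}\tau)/\eta(\gamma_0^{-1}\tau)\big)^{24}.$$
In the two cases, $1/u(\gamma\tau)$ has coefficients in $2^{-12}\Z$ and in $\Z$ respectively. So $(2F(\cdot,gh)/\eta^{4n})^6/u$ is integral at every cusp, and $(2F^*(gh))^6\in u(\tau_0)\fO$. Finally $(u+16)^3=ju$, and $j(\tau_0)\in\fP$ because a curve with CM by $k$ is supersingular at $2$. Hence $u(\tau_0)\in\fP$.
\end{proof}

By \eqref{left} and weak approximation, $F^*$ is integral on $\wh M^\times$ and its reduction descends to $\cC$. This gives a map
$$\mathrm{ev}:S\otimes\F\longrightarrow\F^{\cC}.$$
Let $T_\fv$ act on $\F^\cC$ by $(T_\fv G)(t)=\sum_\fw G(t\fw)$, where $\fw$ runs over the primes of $M$ of relative norm $\fv$.

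\begin{lem}\label{smith}
The map $\mathrm{ev}$ commutes with every $T_\fv$.
\end{lem}

\begin{proof}
For $\fv\mid N$ this holds because $w_\fv$ is a uniformiser of $M_\fv$.

Let $\fv\nmid N$. Then $w_\fv$ acts as an involution on the neighbours $h$. The fixed ones are the lattices stable under $\cO_M$, so they correspond to the primes $\fw$ of norm $\fv$. Let $t\in\wh M^\times$ be a unit at $2$. We have $wth=t(w_\fv hw_\fv^{-1})w$. By \eqref{left} and the definition of $S$, it follows that $F^*(tw_\fv h)=F^*(th)$. So each pair of non-fixed neighbours contributes $2F^*(th)$. This lies in $\fP$ by Lemma \ref{integral}.
\end{proof}

Since $E[2]\otimes\F$ is induced from $\chi$, we have $a_\fv\equiv\sum_\fw\chi_K(\fw)$ for $\fv\nmid2N$. For $\fv\mid2N$ both sides are $1$ in $\F$. A subscript $\fm$ denotes the generalised eigenspace for the eigenvalues $a_\fv$, $\fv\nmid N$.

Let $V^\pm\subset\F^\cC$ be the subspace on which the odd part of $\cC$ acts by $\chi_K^{\pm1}$. Its dimension is the order $h_2$ of the $2$-part of $\cC$. Every class $\sigma\in\cC$ contains a split prime, for which $T_\fv=\sigma+\sigma^{-1}$. It follows that
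$$(\F^\cC)_\fm=V^+\oplus V^-.$$
A genuine eigenfunction in $V^+$ is killed by $(\sigma-\chi_K(\sigma))(\sigma-\chi_K(\sigma)^{-1})$. The second factor is invertible on $V^+$ when $\chi_K(\sigma)\neq1$, and such $\sigma$ generate $\cC$. The same applies to $V^-$. So the eigenfunctions in $(\F^\cC)_\fm$ are the linear combinations of $\chi_K$ and $\chi_K^{-1}$.

\begin{defn}
For an admissible field $K$, let $c(K)\in\F$ be the coefficient of $\chi_K$ in $\mathrm{ev}(\bF_K)$. For an admissible algebra $A=\prod K_i$, put $c(A)=\prod c(K_i)$.
\end{defn}

\begin{prop}\label{small}
If $c(K)\neq0$, then $\dim(S\otimes\F)_\fm\leq h_2$.
\end{prop}

\begin{proof}
Compose $\mathrm{ev}$ with the projection to $V^+$. The kernel on $(S\otimes\F)_\fm$ is stable under all $T_\fv$. If it is non-zero, it contains a simultaneous eigenvector. The eigenvalues are $a_\fv$ for all $\fv$, since $T_\fv^2=1$ for $\fv\mid N$. An element of $S\otimes\F$ is determined by its coefficients. So this eigenvector is a multiple of $\bF_K$, contrary to $c(K)\neq0$.
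\end{proof}

\subsection{The field of rationals}
Here we translate (H3) into a statement about CM values.

\begin{prop}\label{base}
For at least one of the two choices of $\chi$, we have $c(\Q)\neq0$.
\end{prop}

\begin{proof}
We must show that $\mathrm{ev}(\bF_\Q)\neq0$. By (H2) we may pass to the optimal curve through an isogeny of odd degree. Its Manin constant is odd because $N$ is odd (\cite{AU}). The integral of the newform from $i\infty$ to $\tau_0$ is $\pm L(E,1)/2$. By (H3), an odd multiple $\lambda:X_0(N)\to E$ of the modular parametrisation sends $\tau_0$ to a point of order $2$.

The Galois group of $\Q$ permutes the points $x_t=(\tau_0,t)$, $t\in\cC$, and is transitive on the points of order $2$. So we may choose $t$ such that $P=\lambda(x_t)$ has order $2$ and is moved by inertia at $\fP$.

Let $W$ be the Witt ring of $\F$ and $\sigma$ the involution of $W'=W[\sqrt{-N}]$ over $W$. Let $Y/W$ be the smooth fine moduli curve obtained from $Y_0(N)$ by adding an auxiliary odd level structure. An elliptic curve with CM by $\cO_k$ has a model with good reduction over $W'$, namely a canonical lifting (\cite{G}). Hence $x_t$ lifts to some $y\in Y(W')$. The points $y$ and $y^\sigma$ agree modulo $2W'$.

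Suppose that $\lambda:Y\to E$ is not \'etale at the reduction of $y$. Then $P$ and $P^\sigma$ agree modulo $2\fP$. So $P-P^\sigma$ is a non-zero torsion point of the formal group whose parameter has valuation greater than that of $2$. There is no such point.

Thus the differential attached to $\bF_\Q$ does not vanish at the reduction of $y$. By the Kodaira--Spencer isomorphism, $\bF_\Q^6/\eta^{24}$ is a unit at $x_t$. The points $x_t$ and $\tau_0$ are related by an isogeny of odd degree, which changes $\eta^{24}$ by a unit. Therefore $\bF_\Q^*(t)$ is a unit.
\end{proof}

We fix such a $\chi$ for the rest of the article.

\section{Toric periods}
This section shows that $c(K)\neq0$ implies the non-vanishing of the central value. We choose a quaternion algebra in \S3.1, find its eigenform at the fixed points in \S3.2 and compute a period in \S3.3.

\subsection{Setup}
Let $d$ be as in Theorem \ref{twist}. Since $a_d$ is odd, $d$ splits in $k$ and $\chi$ is non-trivial on the primes above it. Let $K$ be an admissible field of degree $n$ in which $d$ splits completely.

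Let $B$ be the definite quaternion algebra over $\Q$ with $\bi^2=-d$, $\bj^2=-N$ and $\bi\bj=-\bj\bi$. The order generated by $(1+\bi)/2$ and $\bj$ has reduced discriminant $dN$. The algebra splits at $d$. Enlarging the order to a maximal one at $d$ gives an Eichler order $R$ of reduced discriminant $N$. The element $\bj$ generates the radical of $R_p$ for $p\mid N$ and is a unit elsewhere. The finite primes ramified in $B$ divide $N$ and are odd in number.

Identify $M$ with $K(\bj)$. The element $\bi$ is a unit away from $d$. At $d$ it has norm $d$ and normalises $k$. Hence $\bi\in\fd\wh R^\times$, where $\fd$ is an idele generating a prime of $k$ above $d$. Put
$$B_K=B\otimes K,\qquad U=(R\otimes\wh\cO_K)^\times,\qquad X=B_K^\times\backslash\wh B_K^\times/\wh K^\times U.$$
Let $V$ be the group of functions $\psi:X\to\Z$ with $\psi(g\bj)=\psi(g)$.

\begin{lem}\label{JL}
We have $\dim(V\otimes\F)_\fm=\dim(S\otimes\F)_\fm$. Moreover, $V$ contains an eigenform with the eigenvalues $a_\fv$.
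\end{lem}

\begin{proof}
Consider a system of eigenvalues in $V\otimes\C$ congruent to $(a_\fv)$. It does not come from a one-dimensional representation, as $a_\fv$ is odd for some $\fv\nmid2N$. By the Jacquet--Langlands correspondence \cite{JL}, it belongs to a newform of level dividing $N$. The residual Galois representation (\cite{Ta}) is $E[2]$, which is ramified at every $\fv\mid N$. So the level is exactly $N$, and the system occurs once.

For $\fv\mid N$, the signs of $\bj_\fv$ and $w_\fv$ on the two new vectors differ exactly when $B_K$ ramifies at $\fv$. The number of such $\fv$ is an odd multiple of $n$. Hence the sign conditions defining $V$ and $S$ correspond, which proves both claims.
\end{proof}

Fix such an eigenform $\psi_K\in V$, not divisible by $2$.

\subsection{Fixed points}
The inclusion $M\subset B_K$ maps $\cC$ into the fixed locus of $\bj$ on $X$. We now determine $\psi_K$ there.

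\begin{prop}\label{values}
Suppose that $c(K)\neq0$. There is $c\in\F^\times$ such that
$$\psi_K(t)\equiv c\,\big(\chi_K(t)+\chi_K(\fd/t)\big)\qquad(t\in\cC).$$
\end{prop}

\begin{proof}
The restriction map $V\otimes\F\to\F^\cC$ commutes with $T_\fv$ for $\fv\nmid N$, by the pairing used for Lemma \ref{smith}. Its image consists of the functions that are constant on the fibres of $\cC\to X$. Since $\bi t=\overline t\bi\in\overline t\fd U$, the classes $t$ and $\fd/t$ lie in the same fibre.

Conversely, suppose that $t'\in bt\wh K^\times U$ with $b\in B_K^\times$. Both $\bj$ and $b^{-1}\bj b$ lie in $t\bj Ut^{-1}$. So $\zeta=b^{-1}\bj b\bj^{-1}$ lies in $B_K\cap tUt^{-1}$. It has reduced norm one, and hence finite order. From $(\zeta\bj)^2=\bj^2$ we get $\bj\zeta\bj^{-1}=\zeta^{-1}$. There are two cases.
\begin{itemize}
\item The order of $\zeta$ is not divisible by $4$. Then $\zeta=\pm\rho^2$ for a power $\rho$ of $\zeta$. The element $b\rho$ conjugates $\bj$ to $\pm\bj$, so it lies in $M^\times\cup M^\times\bi$. Thus $t'=t$ or $t'=\fd/t$ in $\cC$.
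\item The order is divisible by $4$. A power of $\zeta$ of order $4$ anticommutes with $\bj$, so it lies in $M^\times\bi\cap tUt^{-1}$. Thus $t=\fd/t$ in $\cC$. By symmetry $t'=\fd/t'$.
\end{itemize}
For any $G\in\F^\cC$, the function $G(t)+G(\fd/t)$ is therefore constant on fibres; in the second case it vanishes at both points. As $G$ runs over $V^+$, these functions form a subspace of $(\F^\cC)_\fm$ of dimension $h_2$.

By Proposition \ref{small} and Lemma \ref{JL}, restriction is thus injective on $(V\otimes\F)_\fm$. So $\psi_K$ restricts to a non-zero combination of $\chi_K$ and $\chi_K^{-1}$. Its invariance under $t\mapsto\fd/t$ gives the formula.
\end{proof}

\subsection{Non-vanishing}
We apply this description to the period along the other quadratic subfield $M'=K(\bi)$.

\begin{thm}\label{period}
Let $K$ be an admissible field in which $d$ splits completely. If $c(K)\neq0$, then $L(E/K(\sqrt{-d}),1)\neq0$.
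\end{thm}

\begin{proof}
Let $\cC'=\wh M'^\times/M'^\times\wh K^\times\wh\cO_{M'}^\times$ and $P=\sum_{s\in\cC'}\psi_K(s)$. By Waldspurger's theorem \cite{Wa}, the non-vanishing of this toric period implies that of $L(E/M',1)$. We show that $P$ is odd.

We have $\psi_K(\overline s)=\psi_K(\bj s\bj^{-1})=\psi_K(s)$. So only classes fixed by conjugation matter. For such a class write $\overline s=\beta su$, with $\beta\in M'^\times$ and $u\in\wh K^\times\wh\cO_{M'}^\times$. Put $\bj_s=\beta^{-1}\bj$. Then
$$\bj_ss=su\bj,\qquad\bj_s^2=-N/\Nm_{M'/K}(\beta).$$

Suppose first that $K(\bj_s)\not\cong M$. This quadratic field is then not contained in $K(E[2])$. By Chebotarev's theorem, there is a prime $\fv\nmid2N$ inert in $K(\bj_s)$ with $a_\fv$ odd. The element $(u\bj)_\fv$ acts on the neighbours $h$ as an involution without fixed points, and it preserves $h\mapsto\psi_K(sh)$. Hence $a_\fv\psi_K(s)=T_\fv\psi_K(s)$ is even.

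Suppose next that $K(\bj_s)\cong M$. Then $\Nm_{M'/K}(\beta)$ is a square, so $\beta\in K^\times\overline\gamma/\gamma$ for some $\gamma\in M'^\times$ by Hilbert's Theorem 90. The ideal of $s/\gamma$ differs from its conjugate by an ideal of $K$, which is trivial by comparison of norms. So $s$ is represented by
$$\bi_J=\prod_{\fv\in J}\bi_\fv$$
for a set $J$ of primes above $d$.

If $\bi_J$ is trivial in $\cC'$, its ideal is $(\gamma')$ times an ideal of $K$, and $\gamma'/\overline{\gamma'}$ is a root of unity. As $d>3$ splits in $K$, the only roots of unity in $M'$ are $\pm1$. Thus $\gamma'\in K\cup K\bi$. It follows that two different sets $J$ give the same class exactly when they are complementary.

The point $\bi_J$ of $X$ is the image of $\prod_{\fv\in J}\fd_\fv\in\cC$. Proposition \ref{values} now gives
$$P\equiv c\sum_{\{J,J^c\}}\big(\chi(\fd)^{|J|}+\chi(\fd)^{n-|J|}\big)=c\,(1+\chi(\fd))^n\neq0.\qedhere$$
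\end{proof}

\section{Variation of the field}
This section relates the invariants $c(A)$ of different algebras of the same degree. In \S4.1 and \S4.2 we construct a generating series and prove its modularity. In \S4.3 we impose local conditions. In \S4.4 we compute its coefficients modulo $2$, and in \S4.5 we obtain new fields.

\subsection{Setup}
We begin by writing the vectors of $\pi_A$ as orbital integrals.

For $p\nmid N$, let $\alpha_p,\beta_p$ be the roots of $X^2-a_pX+p$. For $p\mid N$, put $\alpha_p=a_p$ and $\beta_p=pa_p$. Let $\mu,\mu'$ be the unramified characters of $\wh\Q^\times$ that send the uniformiser at $p$ to $\alpha_p$ and $\beta_p$ respectively. For a totally real algebra $A$ and $\varphi\in\cS(A_p^2)$, put
$$a_\varphi(y)=\int_{A_p^\times}\varphi(t,y/t)\,\mu(\Nm t)\,\mu'(\Nm(y/t))\,d^\times t.$$
The group $\SL_2(A_p)$ acts on $\cS(A_p^2)$ by the Weil representation of the form $(a,b)\mapsto ab$. We use the following facts from \cite[\S3]{JL}.
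\begin{itemize}
\item[(W1)] For $p\nmid N$, the map $\varphi\mapsto a_\varphi$ is an equivariant surjection onto $\pi_{A,p}$.
\item[(W2)] For $p\mid N$, it is an equivariant surjection onto a reducible principal series that contains $\pi_{A,p}$. The $\varphi$ supported on $(A_p^\times)^2$ map onto $C_c^\infty(A_p^\times)\subset\pi_{A,p}$.
\end{itemize}

Let $W_n$ be the space of triples $z=(x,u,u')$, where $x$ is an $n\times n$ matrix, $u$ a column and $u'$ a row. The group $\GL_n$ acts by $hz=(hxh^{-1},hu,u'h^{-1})$. Let $\delta(z)$ be the determinant of the columns $x^iu$, and $\delta'(z)$ that of the rows $u'x^i$, for $0\leq i<n$. For $\Phi\in\cS(W_n(\wh\Q))$ and $\delta\delta'(z)$ invertible, put
$$O(z,\Phi)=\int_{\GL_n(\wh\Q)}\Phi(hz)\,\mu(\delta(hz))\,\mu'(\delta'(hz))\,dh.$$
The integrand has compact support, since the columns bound $h$ and the rows bound $h^{-1}$. Call $\Phi$ \emph{regular} if, for every $p\mid N$, the $p$-component of $\delta\delta'$ is non-zero on its support.

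Throughout, $f\in\Q[X]$ is monic of degree $n$ with distinct real roots. Let $Q(f)$ be half the sum of their squares. Identify $A_f=\Q[X]/(f)$ with $\Q^n$ by the power basis, and let $x_f$ be multiplication by $X$. Put
$$z_f(a,b)=(x_f,\ a,\ \tr(b\,\cdot)).$$
Its invariants are $\delta=\Nm a$ and $\delta'=\disc(f)\,\Nm b$.

Call $z\in W_n(\Q)$ \emph{positive} if the matrix $(u'x^{i+j}u)_{0\leq i,j<n}$ is positive definite. Then $u$ is cyclic and $x$ is self-adjoint for a definite form. So the $z_f(1,\nu)$ with $\nu\gg0$ form a set of representatives of the positive orbits.

The metaplectic cover of $\SL_2(\Z)$ has two commuting right Weil actions on $\cS(W_n(\wh\Q))$. We write $|_1$ for the action in $x$, attached to the form $\frac12\tr(x^2)$. We write $|_2$ for the action in $(u,u')$, attached to $u'u$. In each, $\smat1101$ multiplies by $\be$ of the form, and $\smat0{-1}10$ acts as the Fourier transform up to an eighth root of unity.

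\begin{lem}\label{forms}
For regular $\Phi$, there is $F_{f,\Phi}\in\pi_{A_f}$ with coefficient function $y\mapsto O(z_f(1,y),\Phi)$. If $\Phi|_2\gamma$ is also regular, then $F_{f,\Phi}(\cdot,1)|\gamma=F_{f,\Phi|_2\gamma}(\cdot,1)$.
\end{lem}

\begin{proof}
As $x_f$ is regular semisimple, the $h$ for which $hx_fh^{-1}$ lies in a given compact set form a compact set modulo $\wh A_f^\times$. Apply this to the projection of the support of $\Phi$. Choose $\rho\in C_c^\infty(\GL_n(\wh\Q))$ with $\int_{\wh A_f^\times}\rho(ht)\,d^\times t=1$ for these $h$. Put
$$\varphi(a,b)=\mu'(\disc f)\int\rho(h)\,(\mu/\mu')(\det h)\,\Phi(hz_f(a,b))\,dh.$$
Unfolding gives $O(z_f(1,y),\Phi)=a_\varphi(y)$. The map $\Phi\mapsto\varphi$ commutes with the Weil actions, because $\GL_n$ preserves $u'u$ and acts with determinant one. Now apply (W1) and (W2).
\end{proof}

\subsection{Modularity}
For regular $\Phi$, consider the series
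$$Z(\tau,\tau';\Phi)=\sum_fq^{Q(f)}F_{f,\Phi}(\tau',1).$$
Only finitely many $f$ contribute to each power of $q$, since their roots and denominators are bounded. We also write $|_1$ and $|_2$ for the slash operators in $\tau$ and $\tau'$.

\begin{thm}\label{modular}
The series $Z(\Phi)$ is a finite sum of products of a modular form of weight $n^2-n/2$ in $\tau$ and a cusp form of weight $2n$ in $\tau'$. There is an $e$, depending on $\Phi$, such that $Z(\Phi)|_1\gamma=Z(\Phi|_1\gamma)$ for all $\gamma\equiv1\bmod N^e$.
\end{thm}

\begin{proof}
We use induction on $n$, taking $Z$ to be constant for $n=0$. For large $e$, such $\gamma$ act by scalars on the components of $\Phi$ at $N$, in either action. So they preserve regularity. The analogous identity for $|_2$ is Lemma \ref{forms}.

By that lemma, all $F_{f,\Phi}(\cdot,1)$ are cusp forms on a congruence subgroup that fixes $\Phi$ under $|_2$. Choose a basis $G_i$ of this space of cusp forms, dual to the Fourier coefficients of certain indices $m_i>0$. Then $Z=\sum_iZ_{m_i}(\tau)G_i(\tau')$, where
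$$Z_m(\tau;\Phi)=\sum_zO(z,\Phi)\,q^{\tr(x^2)/2}$$
and $z$ runs over the positive orbits with $u'u=m$. The same basis serves for $\Phi|_1\gamma$. So it suffices to treat each $Z_m$.

Let $e_1$ be the first basis vector. The group $\GL_n$ is transitive on pairs with $u'u=m$, and the stabiliser of $(e_1,me_1^t)$ is $\GL_{n-1}$. Choose $\rho\in C_c^\infty(\GL_n(\wh\Q))$ such that $\int_{\GL_{n-1}(\wh\Q)}\rho(hh')\,dh'=1$ whenever $h(e_1,me_1^t)$ lies in the projection of the support of $\Phi$. For an $n\times n$ matrix $x$, put
$$\Phi_m(x)=\mu'(m)^n\int\rho(h)\,(\mu/\mu')(\det h)\,\Phi\big(h(x,e_1,me_1^t)\big)\,dh.$$
The map $\Phi\mapsto\Phi_m$ commutes with the Weil action in $x$.

Write $x=\smat a{u_0'}{u_0}{x_0}$ with $z_0=(x_0,u_0,u_0')\in W_{n-1}$. The columns $e_1,xe_1,x^2e_1,\dots$ differ from $e_1,u_0,x_0u_0,\dots$ by a unitriangular substitution, and likewise for the rows. Hence $(x,e_1,e_1^t)$ and $z_0$ have the same $\delta$ and $\delta'$, and one is positive exactly when the other is. In particular $\Phi_m$ is a finite sum $\sum_j\phi_j(a)\Psi_j(z_0)$ with $\Psi_j$ regular. We also have the orthogonal decomposition
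$$\tfrac12\tr(x^2)=\tfrac12a^2+\tfrac12\tr(x_0^2)+u_0'u_0.$$
Unfolding $\rho$ therefore gives
$$Z_m(\tau;\Phi)=\sum_j\Big(\sum_{a\in\Q}\phi_j(a)q^{a^2/2}\Big)Z(\tau,\tau;\Psi_j).$$
The first factor is a theta series of weight $\frac12$, equivariant in $\phi_j$. By induction, the second is modular of weight $(n-1)^2-\frac{n-1}2+2(n-1)$, and equivariant for the simultaneous actions $|_1$ and $|_2$. The weights add up to $n^2-n/2$. The Weil action of an orthogonal sum is the tensor product of the Weil actions, so the equivariance follows too.
\end{proof}

\subsection{Local conditions}
We now choose the data to which Theorem \ref{modular} will be applied.

Let $A$ be an admissible algebra of degree $n\geq2$, and write $A=A_{f_0}$ with $f_0\in\Z[X]$. By Chebotarev's theorem, infinitely many primes $p$ split completely in $A$ and have $a_p$ odd. Let $r\nmid2N$ be one of them. Let $\Sigma$ be a finite set of primes containing the divisors of $2Nr\,\disc(f_0)$. Let $\ell\notin\Sigma$ be another prime that splits completely in $A$ and has $a_\ell$ odd.

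For $p\in\Sigma$, take a compact open neighbourhood $\cU_p$ of $f_0$ among the monic polynomials over $\Z_p$. We take it so small that Krasner's lemma identifies $A_{f,p}$ with $A_p$, continuously in $f\in\cU_p$. Put $\cU=\prod\cU_p$. Only finitely many real-rooted $f\in\Z[X]$ have $Q(f)=Q(f_0)$. We shrink $\cU$ so that $f_0$ is the only one in it.

For $p\in\Sigma$ other than $r$, put $\xi_p=\xi_p^0$. Let $\fr\in k_r^\times$ generate a prime above $r$, and let $\zeta\in\fO$ lift $\chi(\fr)$. Put
$$\xi_r=\prod_{\fv\mid r}(\fr_\fv-\zeta^{-1})\,\xi_r^0,$$
where $\fr_\fv$ denotes $\fr$ acting in the factor $\GL_2(A_\fv)$. This vector will remove the $\chi_K^{-1}$-components of the CM values.

At $\ell$ we use a test function modelled on simple supercuspidal representations (\cite{GR}). A \emph{chain} in $\Q_\ell^n$ is a sequence of lattices $\Lambda_i\subset\Lambda_{i+1}$, each of index $\ell$ in the next, with $\Lambda_{i+n}=\ell^{-1}\Lambda_i$. Fix a chain with $\Lambda_0=\Z_\ell^n$, and put
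$$I_j=\{x: x\Lambda_i\subset\Lambda_{i+j}\text{ for all }i\}.$$
Let $\phi_0$ be the indicator function of the set of $x\in I_{n-1}$ with $\det(\ell x)\in\ell+\ell^2\Z_\ell$. For such $x$, the characteristic polynomial of $\ell x$ is Eisenstein.

The dual of $I_j$ is $I_{n-1-j}$. The space $I_{n-1}/I_{n-2}\cong\F_\ell^n$ is thus dual to $I_1/I_0$, and in it the support of $\phi_0$ is given by $\prod x_i=(-1)^{n-1}$. So the Fourier transform $\wh\phi_0$ is supported on $I_1$. There it is a fixed power of $\ell$ times the sum
$$\sum_{\prod x_i=(-1)^{n-1}}\be\Big(-\sum x_iy_i/\ell\Big).$$
Here $y_i$ is the map $\Lambda_i/\Lambda_{i-1}\to\Lambda_{i+1}/\Lambda_i$ induced by $y\in I_1$. It vanishes exactly when $y\Lambda_i\subset\Lambda_i$. If precisely $s\geq1$ of the $y_i$ vanish, the sum equals
\begin{equation}\label{weight}
(-1)^{n-s}(\ell-1)^{s-1}.
\end{equation}
The eigenvalues of $y\in I_1$ have valuation at least $-1/n$. So either they are integral, or they generate totally ramified extensions of degree $n$.

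For $\phi\in\{\phi_0,\wh\phi_0\}$, put $\Phi_\ell=\vol(I_0^\times)^{-1}\phi(x)1_{\Z_\ell^n}(u)1_{\Z_\ell^n}(u')$. For the other $p\notin\Sigma$, put $\Phi_p=1_{W_n(\Z_p)}$. For $f\in\cU$, define
$$\xi_{f,p}(y)=O(z_f(1,y),\Phi_p),\qquad F_{f,\phi}=\bigotimes_{p\in\Sigma}\xi_p\otimes\bigotimes_{p\notin\Sigma}\xi_{f,p}\in\pi_{A_f},$$
and set
$$H_\phi=\sum_{f\in\cU}F_{f,\phi}^*(1)\,q^{Q(f)}.$$

\begin{prop}\label{cusps}
If the coefficients of $H_{\phi_0}$ lie in $\fP$, then so do those of $H_{\wh\phi_0}$.
\end{prop}

\begin{proof}
We first express $H_\phi$ through the series $Z$.

Let $p\mid N$. As a representation of $\SL_2(\Z_p)$, the Steinberg representation is the space of locally constant functions of mean zero on $\mathbb P^1(\Q_p)$. Its subspace $C_c^\infty(\Q_p^\times)$ is the kernel of evaluation at $\infty$. The functions whose support has measure less than $1/n$ span the whole space, and any $n$ of them have a common zero. Hence $\xi_p$ is a finite sum of translates of vectors of $C_c^\infty(A_p^\times)$ by diagonally embedded elements of $\SL_2(\Z_p)$.

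Next let $p\in\Sigma$ and $\varphi\in\cS(A_p^2)$. For $f\in\cU_p$, put
$$\Phi_p(hz_f(a,b))=\mu'(\disc f)^{-1}\int_{A_p^\times}1_{\GL_n(\Z_p)}(ht^{-1})\,\varphi(ta,b/t)\,d^\times t,$$
and let $\Phi_p$ vanish when the characteristic polynomial is not in $\cU_p$. This is a Schwartz function with $O(z_f(1,y),\Phi_p)=1_{\cU_p}(f)a_\varphi(y)$. If $\varphi$ is supported on $(A_p^\times)^2$, then $\delta\delta'\neq0$ on the support of $\Phi_p$.

Now use (W1) and (W2), and approximate the above elements of $\prod_{p\mid N}\SL_2(\Z_p)$ by elements of $\SL_2(\Z)$ close to $1$ at the other primes of $\Sigma$. We obtain a finite sum
$$H_\phi(\tau)=\eta(\tau_0)^{-4n}\sum_j\big(Z(\Phi^{(j)})|_2\gamma_j\big)(\tau,\tau_0),$$
with $\Phi^{(j)}$ regular. The components of $\Phi^{(j)}$ outside $\Sigma$ are the given ones. Its components in $\Sigma$, and the $\gamma_j$, do not depend on $\phi$. In particular $H_\phi$ is modular.

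Choose $\gamma\in\SL_2(\Z)$ very close to $1$ at the primes of $\Sigma$ and to $\smat0{-1}10$ at $\ell$. Up to a root of unity, $|_1\gamma$ replaces $\phi_0$ by $\wh\phi_0$ and fixes the other components. By Theorem \ref{modular}, $H_{\phi_0}|\gamma$ is a root of unity times $H_{\wh\phi_0}$.

We use the following form of the $q$-expansion principle (\cite[VII, Cor.~3.12]{DR}, after extension of scalars). Let $G$ have integral weight, level $\Gamma(L)$ and coefficients in $\fP$, and let $\gamma$ be congruent to $1$ modulo the $2$-part of $L$. Then $G|\gamma$ has coefficients in $\fP$. Apply this to $G=H_{\phi_0}\theta^n$, where $\theta=\sum_{a\in\Z}q^{a^2/2}$. The series $\theta$ is invertible over $\Z$, and $\gamma$ multiplies it by a root of unity. The claim follows.
\end{proof}

\subsection{The coefficients modulo two}
We show next that $F_{f,\phi}^*(1)$ factors into local terms modulo $\fP$.

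Let $p\notin\Sigma$ and $\cO=\cO_{A_f,p}$. For a lattice $\Lambda\subset A_{f,p}$, let $\Lambda^\vee$ be its trace dual. Let $p^{\deg\Lambda}$ be the generalised index of $\Z_p[X]/(f)$ in $\Lambda$. For $p\neq\ell$, let $m(\Lambda)$ be $1$ if $x_f\Lambda\subset\Lambda$ and $0$ otherwise. For $p=\ell$, let $m(\Lambda)$ be the sum of $\phi(hx_fh^{-1})$ over the chains $h^{-1}\Lambda_\bullet$ with $h^{-1}\Lambda_0=\Lambda$. The function $m$ takes values in $\fO$, is invariant under $A_{f,p}^\times$ and is supported on finitely many orbits. Writing the orbital integral as a sum over lattices gives $\xi_{f,p}=a_\varphi$, where
\begin{equation}\label{lattices}
\varphi=\mu'(\disc f)\sum_{\cO\Lambda=\cO}m(\Lambda)\,(\alpha_p/\beta_p)^{\deg\Lambda}\,1_{\Lambda\times\Lambda^\vee}.
\end{equation}

\begin{prop}\label{coefficient}
For $f\in\cU$, the number $F_{f,\phi}^*(1)$ lies in $\fO$, and its reduction is a multiple of $c(A_f)$. For $f=f_0$ and $\phi=\wh\phi_0$, the multiplier is non-zero.
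\end{prop}

\begin{proof}
Let $p\notin\Sigma$. Since $p$ is odd, $\alpha_p$, $\beta_p$ and the volumes of lattices are units of $\fO$. A partial Fourier transform $\varphi\mapsto\widetilde\varphi$ in the second variable turns the Weil representation into the linear action on $A_{f,p}^2$. In this model the map (W1) sends
\begin{equation}\label{dictionary}
1_{g\cO^2}\longmapsto\epsilon\,\mu'(\Nm\det g)^{-1}\,g\,\xi_p^0\qquad(g\in\GL_2(A_{f,p})),
\end{equation}
with $\epsilon\in\fO^\times$ independent of $g$. For diagonal $g$ this is a direct calculation from the definition of $a_\varphi$. The general case follows by $\SL_2$-equivariance.

The transform of $1_{\Lambda\times\Lambda^\vee}$ is $\vol(\Lambda^\vee)1_{\Lambda\oplus\Lambda}$. So the transform $\widetilde\varphi$ of \eqref{lattices} is an $\fO$-valued function on $A_{f,p}^2/\cO^\times$, invariant under $w\in\GL_2(\Z_p)$.

Every $\fO$-valued Schwartz function on this quotient is an $\fO$-combination of indicator functions of $\cO$-lattices. Indeed, in each field factor, a non-zero point has a basis of neighbourhoods of the form $L\setminus L'$ with $L'\subset L$ lattices. In each factor, the fixed locus of $w$ is the origin or the image of two eigenlines, according as the prime is inert or split in the extension by $\sqrt{-N}$. The $w$-stable lattices span the Schwartz functions on this locus. An invariant function that vanishes on the fixed locus lies in the image of $1+w$. Hence
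\begin{equation}\label{tate}
\widetilde\varphi=\sum_tb_t1_{t\cO^2}+(1+w)\varphi',
\end{equation}
with $t\in(A_f\otimes k)_p^\times$, $b_t\in\fO$ and $\varphi'$ again $\fO$-valued on the quotient.

By \eqref{dictionary}, $F_{f,\phi}$ is an $\fO$-combination of translates of $\bF_{A_f}$ by elements trivial at $2N$. So $F_{f,\phi}^*(1)\in\fO$ by Lemma \ref{integral}.

Insert \eqref{tate} at each of the finitely many $p\notin\Sigma$ with $\xi_{f,p}\neq\xi_p^0$, and expand. A term that involves $1+w$ at some $p$ has the form $(1+w_p)G$. Here $G^*(1)\in\fO$, and the part of $w$ away from $p$ multiplies $G$ by $(-1)^n$. By \eqref{left}, $G^*(w_p)=G^*(1)$. So the term contributes $2G^*(1)\in\fP$.

The remaining terms involve only the functions $\mathrm{ev}(\bF_K)$ for the factors $K$ of $A_f$. The operator defining $\xi_r$ kills each $\chi_K^{-1}$. It fixes each $\chi_K$, as $\zeta-\zeta^{-1}\equiv1$. Therefore
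$$F_{f,\phi}^*(1)\equiv c(A_f)\prod_{p\notin\Sigma}\iota_p,\qquad\iota_p=\epsilon\sum_tb_t\,\mu'(\Nm\det t)^{-1}\,\chi(\Nm_{A_f\otimes k/k}\,t).$$
This proves the first claim.

Now let $f=f_0$ and $\phi=\wh\phi_0$. For $p\neq\ell$ we have $\xi_{f,p}=\xi_p^0$, so only $\iota_\ell$ matters. Write $\ell=\fl\overline\fl$ in $k$, with $\chi(\fl)\equiv\alpha_\ell\equiv\beta_\ell^{-1}$. Let $T_0\in\F$ be the reduction of $\alpha_\ell/\beta_\ell$, a primitive cube root of unity. In one factor $\Q_\ell$ of $A_\ell$, the lattice $\fl^i\overline\fl^j$ enters $\iota_\ell$ with weight $\beta_\ell^{-i-j}\alpha_\ell^{i-j}\equiv T_0^i$. This depends only on its intersection with the $\fl$-eigenline.

Restrict \eqref{tate} to the product of these eigenlines, which we identify with $A_\ell$. The last term becomes divisible by $2$, and $\Lambda\oplus\Lambda$ restricts to $\Lambda$. Up to a unit, $\iota_\ell$ is thus the value at $T=T_0$ of the reduction of the Laurent polynomial
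$$(1-T)^n\sum_{t\in A_\ell^\times/\cO^\times}\widetilde\varphi(t)\,T^{\mathrm{ord}_\ell\Nm t}.$$
The volumes $\vol(\Lambda^\vee)$ are powers of $\ell$, so they are $\equiv1$. By \eqref{lattices}, we may instead evaluate
$$(1-T)^n\sum_{\Lambda\ni1}m(\Lambda)T^{\deg\Lambda}.$$
Lemma \ref{chains} below gives the value $\big((1+T_0)(1+T_0^{-1})\big)^{n-1}=1$.
\end{proof}

It remains to evaluate the sum over chains.

\begin{lem}\label{chains}
Let $f=f_0$, $p=\ell$ and $\phi=\wh\phi_0$. Up to a power of $\ell$,
$$\sum_{\Lambda\ni1}m(\Lambda)T^{\deg\Lambda}=\frac{(\ell-T^{-1})^{n-1}}{1-T}.$$
\end{lem}

\begin{proof}
We have $\Z_\ell[X]/(f)=\Z_\ell^n$, and $x=x_f$ has coordinates $x_1,\dots,x_n$ that are distinct modulo $\ell$. The sum runs over the chains $L_\bullet$ with $xL_i\subset L_{i+1}$ and $1\in L_0$. As $\det x$ is integral, such a chain has $s\geq1$ members per period that are stable under $x$. Its weight is \eqref{weight}. Shifting the indices accounts for the factor $1/(1-T)$. So we may assume that $L_0$ is the smallest member containing $1$.

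The stable members are fractional ideals of $\Z_\ell^n$. The successive quotients in a period are the modules $\F_\ell^J$, for the blocks $J$ of an ordered partition of $\{1,\dots,n\}$. Within such a quotient, the chain is the flag $\langle g\rangle\subset\langle g,xg\rangle\subset\cdots$ for a vector $g$ with no zero coordinate. There are $(\ell-1)^{|J|-1}$ such flags.

Let $\prod\ell^{-e_i}\Z_\ell$ be the smallest stable member containing $1$, so that $e_i\geq0$. Let $J$ be the block just below it. Write $J=J_0\sqcup J_1$, where $e_i=0$ on $J_0$ and $e_i>0$ on $J_1$. Minimality says that $J_0\neq\emptyset$. The sum of $(-1)^b$ over the ordered partitions of a set of size $\kappa$ into any number $b$ of blocks is $(-1)^\kappa$. Summing \eqref{weight} over the other blocks and their flags therefore gives
$$(-1)^{|J|-1}(\ell-1)^{n-|J|}.$$

In $\F_\ell^J$, scale $g$ so that the image of $1$ is $P(x)g$ with $P$ monic of degree less than $|J|$. Then $P=P_0\prod_{i\in J_1}(X-x_i)$, where $\deg P_0<|J_0|$ and $P_0(x_i)\neq0$ for $i\in J_0$. Each such $P_0$ comes from $(\ell-1)^{|J_1|}$ flags, and for these
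$$\deg L_0=\sum e_i+\deg P_0+1-|J_0|.$$
So the contribution depends on $J_1$ only through the sign $(-1)^{|J_1|}$. The sum over $J_1$ vanishes unless all $e_i$ are zero. We are left with
$$\sum_{\kappa=1}^n\binom n\kappa(-1)^{\kappa-1}(\ell-1)^{n-\kappa}B_\kappa,\qquad B_\kappa=\sum_{P_0}T^{\deg P_0+1-\kappa},$$
where $P_0$ runs over the monic polynomials of degree less than $\kappa$ that do not vanish at $\kappa$ given points. Inclusion--exclusion gives
$$B_\kappa=\sum_{j=0}^\kappa\binom\kappa j(-1)^{\kappa-j}\frac{\ell^j-T^{-j}}{\ell-T^{-1}}=\frac{(\ell-1)^\kappa-(T^{-1}-1)^\kappa}{\ell-T^{-1}}.$$
By the binomial theorem, the total is $(\ell-T^{-1})^{n-1}$.
\end{proof}

\subsection{Non-vanishing}
Comparing the two cusps lets us pass from an algebra to a field.

\begin{thm}\label{propagate}
Let $A$ be an admissible algebra of degree $n\geq2$ with $c(A)\neq0$, and let $\Sigma$ be a finite set of primes. There are infinitely many admissible fields $K$ of degree $n$ such that $c(K)\neq0$ and $K_p\cong A_p$ for all $p\in\Sigma$.
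\end{thm}

\begin{proof}
Enlarge $\Sigma$ and choose $\ell$ as in \S4.3. We show that some such field is totally ramified at $\ell$. This suffices, since there are infinitely many choices of $\ell$.

Suppose not. Then $c(A_f)=0$ whenever $f\in\cU$ and $A_{f,\ell}$ is a totally ramified field. Only such $f$ contribute to $H_{\phi_0}$. By Proposition \ref{coefficient}, its coefficients lie in $\fP$. By Proposition \ref{cusps}, so do those of $H_{\wh\phi_0}$.

Consider the coefficient of $q^{Q(f_0)}$ in $H_{\wh\phi_0}$. A contributing $f$ is integral away from $\ell$. If it is not integral at $\ell$, then $A_{f,\ell}$ is a totally ramified field and the contribution lies in $\fP$. If it is integral at $\ell$, then $f=f_0$ by the choice of $\cU$. The contribution of $f_0$ is a unit by Proposition \ref{coefficient}. This is a contradiction.
\end{proof}

\section{Main results}
We now assemble \S\S2--4. The first step controls the Galois group, and the second yields the theorems of the introduction.

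\subsection{Galois groups}

\begin{prop}\label{fields}
Let $n\geq2$ and let $\Sigma$ be a finite set of primes. There are infinitely many admissible $S_n$-fields $K$ with $c(K)\neq0$ in which the primes of $\Sigma$ split completely.
\end{prop}

\begin{proof}
Let $K'$ be such a field of degree $n-1$. For $n=2$ we take $K'=\Q$, by Proposition \ref{base}. For $n>2$ it exists by induction. In the latter case, add to $\Sigma$ unramified primes whose Frobenius elements for $K'$ are a transposition and an $(n-1)$-cycle.

Apply Theorem \ref{propagate} to $A=K'\times\Q$. The Galois group of each resulting field is a transitive subgroup of $S_n$ that contains a transposition and an $(n-1)$-cycle. It is therefore $S_n$.
\end{proof}

\subsection{Central values and rational points}

\begin{proof}[Proof of Theorems \ref{main} and \ref{twist}]
Primes $d$ as in Theorem \ref{twist} exist by Chebotarev's theorem, since $\sqrt{-1}\notin\Q(E[2])$. Fix one and let $E'$ be the corresponding twist. Apply Proposition \ref{fields} with $\Sigma\cup\{d\}$. For each field obtained, Theorem \ref{period} gives
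$$L(E/K,1)\,L(E'/K,1)=L(E/K(\sqrt{-d}),1)\neq0.$$

Both curves are modular over $K$ and have a prime of multiplicative reduction. For such a curve, a non-zero central value implies that the Mordell--Weil and Tate--Shafarevich groups are finite (\cite[Thm.~A]{SZ}).

Finally, $K$ has no proper subfield other than $\Q$. So a $K$-point that is not rational would be a torsion point generating $K$. By Northcott's theorem, each curve has only finitely many torsion points of degree $n$. After discarding finitely many $K$, we have $E(K)=E(\Q)$ and $E'(K)=E'(\Q)$.
\end{proof}

\end{document}
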